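\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{The sharp systolic inequality for scalar curvature on essential manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $n \geq 3$ which is not simply connected. To a Riemannian metric $g$ on $M$ we attach two numbers. The first is the systole $\sys(M,g)$, the length of a shortest non-contractible loop. The second is Perelman's invariant \cite{Perelman},
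\[\lambda(M,g) = \inf \Big\{ \int_M (4 |\nabla \varphi|^2 + R_g \, \varphi^2) \, d\vol_g : \int_M \varphi^2 \, d\vol_g = 1 \Big\},\]
where $R_g$ is the scalar curvature. Note that $\lambda(M,g) \geq \inf_M R_g$.

We call $M$ $k$-essential if the classifying map $M \to B\pi_1(M)$ cannot be deformed into the $(k-1)$-skeleton (cf. \cite{Gromov1}). Essential manifolds, such as spherical space forms, are $n$-essential and hence $(n-1)$-essential. A three-manifold is $2$-essential precisely when its fundamental group is not free.

In this paper we find the best upper bound for the systole in terms of scalar curvature, in all dimensions and for arbitrary fundamental groups.

\begin{theorem}
\label{main}
Let $M$ be a closed $(n-1)$-essential manifold of dimension $n \geq 3$. Then every Riemannian metric $g$ on $M$ satisfies
\begin{equation}
\label{main.inequality}
\sys(M,g)^2 \, \lambda(M,g) \leq n(n-1) \, \pi^2.
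\end{equation}
In particular, if $R_g \geq n(n-1)$, then $M$ contains a non-contractible loop of length at most $\pi$.
\end{theorem}

For three-manifolds containing an embedded projective plane, Bray, Brendle, Eichmair, and Neves \cite{BBEN} proved that $\sys(M,g)^2 \inf_M R_g \leq 6\pi^2$. They bound the area of a minimizing projective plane and apply Pu's inequality. Kazaras and Sweeney \cite{Kazaras-Sweeney} extended this to spectral curvature bounds, and to $S^1 \times \mathbb{RP}^3$ under a bound on the bi-Ricci curvature. The method does not apply to lens spaces of odd order; compare Remark 4.2 in \cite{Richard}. A sharp bound for a different invariant, the stable $2$-systole of $\mathbb{CP}^n$, is proved in \cite{CHZ}.

Non-sharp size estimates in dimension three go back to Gromov and Lawson \cite{Gromov-Lawson} and Schoen and Yau \cite{Schoen-Yau}. Gromov \cite{Gromov2} conjectured that a positive lower bound for the scalar curvature controls the Urysohn $(n-2)$-width. This was recently proved in the preprints \cite{OpenAI1}, \cite{OpenAI2}, \cite{OpenAI3} of OpenAI. It gives (\ref{main.inequality}) with some dimensional constant on the right.

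The constant in (\ref{main.inequality}) is attained by the round $\mathbb{RP}^n$, which has scalar curvature $n(n-1)$ and systole $\pi$. The topological assumption is also optimal: $S^2 \times T^{n-2}$ is $(n-2)$-essential, and it has metrics with $R_g = 2$ and arbitrarily large systole. The round projective space is the only extremal example.

\begin{theorem}
\label{rigidity}
Let $M$ be as in Theorem \ref{main}. If equality holds in (\ref{main.inequality}), then $(M,g)$ is homothetic to the round $\mathbb{RP}^n$.
\end{theorem}

Both results come from the following gap theorem, in which $M$ need not be essential. It says that any finite bound improves to the sharp one.

\begin{theorem}
\label{gap}
Let $M$ be a closed manifold of dimension $n \geq 3$ which is not simply connected. Then the supremum of $\sys(M,g)^2 \, \lambda(M,g)$ over all metrics $g$ is either infinite or at most $n(n-1) \, \pi^2$.
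\end{theorem}

Theorem \ref{main} follows from Theorem \ref{gap} and the width theorem of \cite{OpenAI2}, \cite{OpenAI3}, which we quote only to know that the supremum is finite. Theorem \ref{gap} does not depend on those preprints. To deduce Theorem \ref{rigidity}, we run the Ricci flow for a short time, as in \cite{BBEN}.

The idea behind Theorem \ref{gap} is as follows. Suppose that $\sys(M,g_0) = \pi$ and $\lambda(M,g_0) > nK$, where $K > n-1$. We try to maximize the lowest eigenvalue of $-4\Delta_g + R_g - K \tr_g g_0$ among all metrics $g \geq g_0$. A smooth maximizer would satisfy $\Ric_g + \nabla^2 f \geq K g_0$ for some function $f$. Integrating over a shortest non-contractible loop would then give $K \leq n-1$.

There is no reason to expect a smooth maximizer. Instead, we show that a metric can be stretched, with a definite gain, wherever the Bakry--\'Emery gradient estimate fails for a given function. A maximizing sequence therefore leads to a probability space with a heat flow which obeys this estimate, and whose tangent spaces have dimension at most $n$. On that space we perform the second variation for measures on loops, with the sharp constant $n-1$. It shows that the non-contractible loops form a negligible family. By duality, the systole can then be increased at arbitrarily small cost, which contradicts maximality.

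The stretching of metrics by graphs of prescribed mean curvature, and the use of $\tr_g g_0$ to pay for it, are taken from \cite{OpenAI1}, \cite{OpenAI2}. Deforming a curve of measures by the heat flow for a variable time is a device from optimal transport (see e.g. \cite{Daneri-Savare}, \cite{Baradat-Monsaingeon}). Our duality argument is modeled on \cite{ADS}.

\section{Proof of Theorem \ref{main}}

Here we take Theorem \ref{gap} for granted. The other ingredient is proved in \cite{OpenAI2} for $n \geq 4$ and in \cite{OpenAI3} for $n = 3$.

\begin{theorem}[OpenAI]
\label{width}
For each $n \geq 3$ there is a constant $C_n$ with the following property. Every closed connected $n$-manifold with $\lambda(M,g) \geq 1$ admits a continuous map to a simplicial complex of dimension at most $n-2$ whose fibers have diameter at most $C_n$.
\end{theorem}

Suppose that (\ref{main.inequality}) fails for some metric. By Theorem \ref{gap} and scaling, there is a metric $g$ with $\lambda(M,g) = 1$ and $\sys(M,g) > 2C_n + 2$. Pulling back a fine cover under the map of Theorem \ref{width}, we obtain a finite open cover $\{U_i\}$ of $M$, of multiplicity at most $n-1$, by sets of diameter at most $C_n + 1$. A ball of radius less than half the systole contains no non-contractible loop, so neither does $U_i$.

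The components of the preimages of the $U_i$ cover the universal cover $\tilde{M}$. The nerve of this cover has dimension at most $n-2$, and $\pi_1(M)$ acts freely on it. A partition of unity maps $\tilde{M}$ equivariantly to the nerve. Hence the classifying map factors, up to homotopy, through a complex of dimension at most $n-2$. Thus $M$ is not $(n-1)$-essential.

\section{Proof of Theorem \ref{rigidity}}

Suppose that equality holds in (\ref{main.inequality}), and normalize so that $\sys(M,g) = \pi$ and $\lambda(M,g) = n(n-1)$. Let $g(t)$, $t \in [0,T]$, be the Ricci flow starting at $g$. The next estimate is in the spirit of \cite{Ilmanen-Knopf}.

\begin{proposition}
\label{systole.flow}
For $t \in [0,T]$, we have $\sys(M,g(t))^2 \geq \pi^2 \, (1 - 2(n-1)t)$.
\end{proposition}

\textbf{Proof.}
The function $L(t) = \sys(M,g(t))$ is Lipschitz. Consider an interior time at which it is differentiable, and let $\gamma$ be a shortest non-contractible loop at that time, parametrized by arc length. The length of $\gamma$ touches $L$ from above, so $L' = -\int_\gamma \Ric(\dot\gamma,\dot\gamma)$. For each $s_0$, the arc $\gamma|_{[s_0,s_0+L]}$ lifts to a minimizing geodesic in $\tilde{M}$. The second variation formula gives
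\[\int_{s_0}^{s_0+L} \sin^2 \frac{\pi(s-s_0)}{L} \, \Ric(\dot\gamma,\dot\gamma) \, ds \leq \frac{(n-1)\pi^2}{2L}.\]
Averaging over $s_0$, we obtain $L' \geq -(n-1)\pi^2/L$. \\

By Theorem \ref{main} and Proposition \ref{systole.flow}, we have
\[\lambda(M,g(t)) \leq \frac{n(n-1)}{1-2(n-1)t}\]
for small $t$, with equality at $t=0$. Hence $\lambda' \leq \frac{2}{n} \lambda^2$ at $t=0$. Let $e^{-f/2}$ be the normalized first eigenfunction of $-4\Delta + R_g$, so that $R_g + 2\Delta f - |\nabla f|^2 = \lambda$. Perelman's formula (\cite{Perelman}, Sections 1 and 2) gives
\[\lambda' = 2 \int_M |\Ric + \nabla^2 f|^2 \, e^{-f} \geq \frac{2}{n} \int_M (R_g + \Delta f)^2 \, e^{-f} \geq \frac{2}{n} \, \lambda^2.\]
Both inequalities must be equalities, so $\Ric + \nabla^2 f = (n-1) g$ and $R_g + \Delta f = \lambda$. It follows that $\Delta e^{-f} = 0$. Thus $f$ is constant and $\Ric = (n-1)g$.

Each non-trivial deck transformation moves each point of $\tilde{M}$ by at least $\pi$. By Cheng's maximal diameter theorem \cite{Cheng}, $\tilde{M}$ is the unit sphere. The only non-trivial deck transformation is then the antipodal map.

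\section{Proof of Theorem \ref{gap}}

Assume that the supremum is finite and larger than $n(n-1)\pi^2$. Fix a metric $g_0$ and a number $K > n-1$ such that $\sys(M,g_0) = \pi$ and $\lambda(M,g_0) > nK$.

For a metric $g$ and a smooth measure $m = e^{-f} d\vol_g$, put
\[S(g,m) = R_g + 2\Delta_g f - |\nabla f|^2.\]
The symbols $\dv$ and $\Delta$, without subscript, denote the divergence and the Laplacian weighted by $m$. For a probability measure $\mu = \psi^2 m$ with $\psi$ Lipschitz, let
\[Q_g(\mu) = \int_M \big( 4 |d\psi|_g^2 + (S(g,m) - K \tr_g g_0) \, \psi^2 \big) \, dm.\]
Integration by parts shows that this does not depend on $m$. Let $\Lambda(g)$ be the minimum of $Q_g$, and let $m_g$ be the minimizer. Then $S(g,m_g) - K \tr_g g_0 = \Lambda(g)$, so
\[Q_g(\psi^2 m_g) = \Lambda(g) + 4 \int_M |d\psi|_g^2 \, dm_g.\]
Moreover, $\Lambda(g) \leq \lambda(M,g)$ and $\Lambda(g_0) > 0$.

Let $\mathscr{G}$ be the set of smooth metrics $g \geq g_0$ with $\Lambda(g) \geq \frac{1}{2} \Lambda(g_0)$. By assumption, both $\Lambda$ and the systole are bounded on $\mathscr{G}$. Fix $\eta > 0$ so that $\eta \sys^2 \leq \frac{1}{4} \Lambda(g_0)$ on $\mathscr{G}$. A sequence $g_k \in \mathscr{G}$ is called \emph{maximizing} if $\Lambda(g_k) + \eta \sys(M,g_k)^2$ tends to its supremum over $\mathscr{G}$. In this case $\liminf \Lambda(g_k) \geq \frac{3}{4} \Lambda(g_0)$. An \emph{almost ground state} for $g_k$ is a sequence $\mu_k$ with $Q_{g_k}(\mu_k) - \Lambda(g_k) \to 0$.

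We fix a smooth non-decreasing function $\chi$ with $\chi = 0$ on $(-\infty,0]$ and $\chi = 1$ on $[1,\infty)$. A dot denotes the derivative of a function of one variable. The proof has four steps.

\medskip
\noindent\textit{Step 1: Stretching a metric.}
Given a function $u$, we write $t = |\nabla u|$ and $e = \nabla u/t$. In this step, a prime denotes the derivative along $e$, and $\nabla^\top$ is the part of the gradient orthogonal to $e$. The first two lemmas are variants of results in \cite{OpenAI2}, Section 3.

\begin{lemma}
\label{formula}
On the set $\{t > 0\}$, let $b$ and $y$ be smooth functions such that $Z = by$ takes values in $[0,1)$. Put $H = \dv(be)$ and $\hat{g}^{-1} = g^{-1} - Z \, e \otimes e$. Then
\[S(\hat{g},m) - S(g,m) \geq y'b' + yH' + \mathcal{T} + \dv \big( (by' - yb' + yH) \, e \big),\]
where $\mathcal{T} = |\nabla^\top \log t|^2 - |\nabla^\top \log(t\sqrt{1-Z})|^2$.
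\end{lemma}

\textbf{Proof.}
Locally, write $g = t^{-2} du^2 + g_u$ and $m = e^{-F} du \, d\vol_{g_u}$, so that $f = F - \log t$. Let $A$ and $H_0$ be the second fundamental form and the mean curvature of the level sets. Then
\begin{align*}
R_g &= R_{g_u} - 2t \, \Delta_{g_u}(1/t) - 2H_0' - H_0^2 - |A|^2, \\
\Delta_g f &= \Delta_{g_u} f - \nabla^\top \log t \cdot \nabla^\top f + f'' + H_0 f'.
\end{align*}
With $h = \dv e = H_0 - f'$, this gives
\[S(g,m) = R_{g_u} + 2\Delta_{g_u} F - |\nabla^\top F|^2 - |\nabla^\top \log t|^2 - |A|^2 - h^2 - 2h'.\]
Put $\gamma = \sqrt{1-Z}$. Passing to $\hat{g}$ preserves $g_u$ and $F$, and replaces $t,e,A,h$ by $\gamma t, \gamma e, \gamma A, \gamma h + \gamma'$. Hence
\[S(\hat{g},m) - S(g,m) = \mathcal{T} + Z|A|^2 + \gamma'^2 + Zh' + \dv((Z' + Zh)e).\]
Finally, $Z' + Zh = by' + yH$ and $Zh' = yH' + y'b' - \dv(yb'e)$. \\

For $b = y = t/\sqrt{1+t^2}$ we have $\mathcal{T} \geq 0$, and Lemma \ref{formula} gives
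\begin{equation}
\label{graph}
S(g + du^2,m) - S(g,m) \geq H^2 + \frac{2 \, \nabla u \cdot \nabla H}{\sqrt{1+t^2}}.
\end{equation}
Both sides vanish in the interior of $\{t=0\}$, so (\ref{graph}) holds on all of $M$.

\begin{lemma}
\label{existence}
Let $b: \R \to \R$ be smooth, odd, and bounded, with $\dot{b} > 0$. Let $\Phi$ be a diffeomorphism from an open interval onto $\R$, with $\Phi(0) = 0$ and $\inf \dot\Phi > 0$. For each smooth function $w$, the equation $\dv(b(t)e) = \Phi(u-w)$ has a smooth solution $u$, and $\min w \leq u \leq \max w$.
\end{lemma}

\textbf{Proof.}
We use the continuity method, replacing $w$ by $sw$ with $s \in [0,1]$. The linearization is invertible since $\dot\Phi > 0$. The maximum principle gives the stated bounds for $u$. Applied to $u - sw$, it also bounds $\Phi(u-sw)$. At a positive maximum of $t$, the Bochner formula gives
\[\dot\Phi \cdot (t - sw') = (\dv(b(t)e))' \leq -b(t) \, (\Ric + \nabla^2 f)(e,e).\]
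Since $b$ is bounded, so is $t$. The equation is therefore uniformly elliptic, and the higher estimates follow from \cite{Gilbarg-Trudinger}, Chapters 6 and 13. \\

The next result is the main estimate of this step. It shows that a failure of the gradient bound $|\nabla u| \leq z$ produces a gain, with no loss elsewhere. The constants do not depend on the metric.

\begin{proposition}
\label{stretch}
Let $\alpha > 0$ and $\delta \in (0,1]$. Let $g \geq g_0$ and $m = m_g$, and let $w$ be smooth with $|w| \leq 1$ and $|\nabla w| \leq 1$. Then there are smooth functions $u,z,a$, a vector field $Y$, and a metric $\hat{g} \geq g$ with the following properties.
\begin{itemize}
\item[(i)] We have $u - \alpha \dv Y = w$, $\min w \leq u \leq \max w$, and $|du|_{\hat{g}} \leq C$.
\item[(ii)] We have $z - \alpha \Delta z = \sqrt{|\nabla w|^2 + \delta^2} - \alpha K a z$. Moreover, $0 < z \leq 2$, $0 \leq a \leq 1$, and $a = |e|_{g_0}^2$ where $t \geq \delta$.
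\item[(iii)] Where $t \leq z+1$, we have $Y = \nabla u$ and $\hat{g} \leq (1 + C(t-z)_+) \, g$.
\item[(iv)] There is a function $U \geq 0$ such that
\[Q_{\hat{g}}(\psi^2 m) \geq \Lambda(g) + \int_M (|d\psi|_{\hat{g}}^2 + U\psi^2) \, dm\]
for all probability measures $\psi^2 m$. For each $\theta > 0$, we have $U \geq c(\theta)$ where $t - z \geq \theta$, and $U \geq c(\theta) \, |\nabla(t-z)|^2$ where $\theta \leq t-z \leq 1$.
\end{itemize}
Here, $C$ and the positive function $c$ depend only on $\alpha$ and $K$.
\end{proposition}

\textbf{Proof.}
We will choose $T \geq 8$ large and then $\varepsilon > 0$ small, depending only on $\alpha$ and $K$. Within this proof, $C$ is independent of $\varepsilon$. Let
\[b(t) = t \, \big( 1 + \varepsilon \, \chi(t-T) \, t^2 \big)^{-1/2}\]
for $t \geq 0$. This function is bounded, and $\dot{b} > 0$ if $\varepsilon$ is small. By Lemma \ref{existence}, there is a function $u$ such that $Y = b(t)e$ satisfies $H = \dv Y = (u-w)/\alpha$. Note that
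\[|H| \leq 2/\alpha, \qquad H' \geq (t - |\nabla w|)/\alpha.\]
Choose a smooth function $a: M \to [0,1]$ which equals $|e|_{g_0}^2$ where $t \geq \delta/(1+\alpha K)$, and define $z$ by the linear equation in (ii). The maximum principle gives $\delta/(1+\alpha K) \leq z \leq 2$. Since $z$ and $\Delta z$ are bounded, integration by parts yields
\begin{equation}
\label{caccioppoli}
\int_M \varphi^2 |\nabla z|^2 \, dm \leq C \int_M (\varphi^2 + |\nabla \varphi|^2) \, dm
\end{equation}
for every Lipschitz function $\varphi$.

Fix a smooth convex function $\beta$ which vanishes on $(-\infty,0]$ and is positive elsewhere. Define $\hat{g}$ as in Lemma \ref{formula}, with
\[y = \varepsilon y_1 + \varepsilon^2 y_2, \qquad y_1 = \chi(t-3) \, b(t), \qquad y_2 = \chi(6-t) \, \beta(t-z).\]
Since $y = 0$ near $\{t=0\}$, the metric $\hat{g}$ is smooth. We have $Z \leq C\varepsilon$ where $t \leq T+1$, and $\hat{g} = g + \varepsilon \, du^2$ elsewhere. Thus (i)--(iii) hold.

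To prove (iv), put $D = S(\hat{g},m) - S(g,m) + KZ|e|_{g_0}^2$. Then
\[Q_{\hat{g}}(\psi^2 m) = \Lambda(g) + \int_M (4|d\psi|_{\hat{g}}^2 + D\psi^2) \, dm.\]
Let $\chi_1 = \chi(\frac{t-4}{T-4})$, and consider the vector field
\[W = (by' - yb' + yH) \, e - \varepsilon \chi_1 H Y + \varepsilon^2 y_2 \nabla z.\]
It vanishes where $t \geq T$. Since $H' > 0$ where $t \geq 4$, we have
\[\dv(\chi_1 H Y) = \chi_1 (H^2 + bH') + bH\chi_1' \geq bH\chi_1'.\]
Where $t \geq T$, the function $Z = \varepsilon b^2$ depends only on $t$, and $0 \leq t\dot{Z} \leq 2(1-Z)$. Hence $\mathcal{T} \geq 0$ there, and Lemma \ref{formula} gives $D \geq yH' \geq \varepsilon/\alpha$.

Where $t \leq T$, we have $b = t$ and $Z = ty$, so
\[\mathcal{T} = \frac{\nabla^\top Z \cdot \nabla^\top \log t}{1-Z} - \frac{|\nabla^\top Z|^2}{4(1-Z)^2} \geq \nabla^\top y \cdot \nabla^\top t - CE,\]
with $E = |\nabla y|^2 + y^2 |\nabla t|^2$. On this set, Lemma \ref{formula} gives
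\begin{align}
\label{two.brackets}
D - \dv W &\geq \varepsilon \, \big[ \dot{y}_1 |\nabla t|^2 + y_1 H' + tH\chi_1' \big] \\
&\quad + \varepsilon^2 \, \big[ \nabla y_2 \cdot \nabla(t-z) + y_2 \, (H' + Kt|e|_{g_0}^2 - \Delta z) \big] - CE. \notag
\end{align}
Let $U_1 = \dot{y}_1 |\nabla t|^2 + y_1$ where $t \leq T$, and $U_1 = 1$ elsewhere. Let
\[U_2 = \dot\beta(t-z) \, |\nabla(t-z)|^2 + (t-z) \, \beta(t-z)\]
where $t \leq 5$, and $U_2 = 0$ elsewhere. Let $I$ be the indicator function of $\{5 \leq t \leq 6\}$.

The term $tH\chi_1'$ is supported where $y_1 = t$, and its size is at most $\frac{2 \sup \dot\chi}{\alpha(T-4)} \, t \, |\nabla t|$. We fix $T$ so large that this is at most half the sum of the other two terms in the first bracket. That bracket is then at least $U_1/C$. Where $y_2 > 0$, we have $t > z$, and the equation for $z$ gives
\[H' + Kt|e|_{g_0}^2 - \Delta z \geq (t-z)/\alpha.\]
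Hence the second bracket is at least $U_2/C - C(U_1 + I|\nabla z|^2)$. Using $y_1 \leq t\dot{y}_1$ and $\beta(s) \leq s\dot\beta(s)$, we also obtain
\[E + |W|^2 \leq C\varepsilon^2 U_1 + C\varepsilon^4 \big( U_2 + (I + y_2^2) |\nabla z|^2 \big)\]
where $t \leq T$. Applying (\ref{caccioppoli}) first to $\varphi = \chi(t-4) \chi(7-t) \psi$ and then to $\varphi = y_2 \psi$ gives
\[\int_M (I + y_2^2) |\nabla z|^2 \psi^2 \, dm \leq C \int_{\{t \leq T\}} \big( (U_1 + U_2)\psi^2 + |\nabla \psi|^2 \big) \, dm.\]
Finally,
\[\int_M \psi^2 \dv W \, dm \geq -\int_{\{t \leq T\}} (|\nabla \psi|^2 + |W|^2 \psi^2) \, dm,\]
and $|\nabla \psi|^2 \leq 2 |d\psi|_{\hat{g}}^2$ where $t \leq T$. We multiply (\ref{two.brackets}) by $\psi^2$, integrate, and insert these bounds. For small $\varepsilon$, the result is
\[\int_M D\psi^2 \, dm \geq \frac{1}{C} \int_M (\varepsilon U_1 + \varepsilon^2 U_2) \, \psi^2 \, dm - 3 \int_M |d\psi|_{\hat{g}}^2 \, dm.\]
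Since $U_1 \geq 1$ where $t \geq 5$, property (iv) holds with $U = (\varepsilon U_1 + \varepsilon^2 U_2)/C$. \\

\noindent\textit{Step 2: Passing to a limit.}
Embed $(M,g_0)$ isometrically in $\R^q$. Let $\mathscr{P}$ be the set of polynomials with rational coefficients in variables $x_1,x_2,\ldots$. List all pairs consisting of a polynomial and a positive rational number as $(w_j,\alpha_j)$, $j > q$, in such a way that $w_j$ involves only $x_1,\ldots,x_{j-1}$. We use $G_{\alpha_j} w_j$ as another name for the variable $x_j$.

Fix a maximizing sequence $g_k^q$. For each $k$, we interpret the variables as functions on $M$. The first $q$ of them are the coordinates of the embedding. Suppose that $g_k^{j-1}$ and $x_1,\ldots,x_{j-1}$ have been defined, and that these functions and their gradients are bounded independently of $k$. Divide $w_j$ by a large constant independent of $k$, and apply Proposition \ref{stretch} with $g = g_k^{j-1}$, $\alpha = \alpha_j$, and $\delta = 1/k$. Let $g_k^j = \hat{g}$, and let $x_j$ be $u$ multiplied by that constant.

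In this way we obtain constants $C_j$ such that $|x_j| \leq C_j$ and $|dx_j|_{g_k^N} \leq C_j$ for $j \leq N$. Neither $\Lambda$ nor the systole decreases in the process. Hence each sequence $g_k^j$ is maximizing, and $\Lambda(g_k^j) - \Lambda(g_k^{j-1}) \to 0$ as $k \to \infty$.

Let
\[X = M \times \prod_{j>q} [-C_j,C_j] \subset \R^{\mathbb{N}}.\]
Let $\Omega$ be the set of pairs $(x,\Gamma)$, where $x \in X$ and $\Gamma = (\Gamma_{ij})_{i,j \geq 1}$ is positive semi-definite of rank at most $n$. We require that $\Gamma_{jj} \leq C_j^2$, and that each vector $(\Gamma_{1j},\ldots,\Gamma_{qj})$ is tangent to $M$ at $(x_1,\ldots,x_q)$. Both $X$ and $\Omega$ are compact and metrizable. Choose Borel maps $Dx_j: \Omega \to \R^n$ with $Dx_i \cdot Dx_j = \Gamma_{ij}$. A \emph{cylinder function} is a smooth function $w$ on $X$ which depends on finitely many coordinates. We put $Dw = \sum_j \partial_j w \, Dx_j$. For $\xi \in \R^n$, let
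\[\bar\kappa(\xi) = \frac{1}{|\xi|} \sum_{i \leq q} (\xi \cdot Dx_i)^2, \qquad \bar\kappa(0) = 0.\]

We call a probability measure $\omega$ on $\Omega$ \emph{admissible} if the following conditions hold for all $w,\phi \in \mathscr{P}$ and all rational $\alpha > 0$.
\begin{itemize}
\item[(a)] $\int (\alpha \, DG_\alpha w \cdot D\phi + (G_\alpha w - w) \, \phi) \, d\omega = 0$.
\item[(b)] If $\phi \geq 0$ on $X$, then
\[\int \phi \, |DG_\alpha w| \, d\omega \leq \int G_\alpha \phi \, \big( |Dw| - \alpha K \bar\kappa(DG_\alpha w) \big) \, d\omega.\]
\item[(c)] If $u = G_1 w$, then, almost everywhere,
\[2\alpha \, |DG_\alpha u|^2 \leq G_\alpha(u^2) - u^2 - 2\alpha \, G_\alpha(u(u-w)).\]
\end{itemize}
The admissible measures form a weakly compact convex set.

The functions $x_1,\ldots,x_N$ and the inner products of their differentials with respect to $g_k^N$ define a map $\iota_k^N: M \to \Omega$. All other entries are set equal to zero.

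\begin{proposition}
\label{admissible}
For each large $N$, let $\mu_k^N$ be an almost ground state for $g_k^N$, and let $\omega^N$ be a subsequential limit of $(\iota_k^N)_* \mu_k^N$ as $k \to \infty$. Then every subsequential limit of $\omega^N$ is admissible.
\end{proposition}

\textbf{Proof.}
Each condition is closed and involves finitely many variables. It therefore suffices to check it for $\omega^N$ with $N$ large. We fix $N$, drop the index $k$, and let $k \to \infty$.

Suppose that $\mu^j$ is an almost ground state for $g^j$, where $q < j \leq N$. Write $\mu^j = \psi^2 m_{g^{j-1}}$. The integral in (iv), for the $j$-th stretching, tends to zero. Let $\zeta_j = \chi(2 - (t-z)/\theta)$, where $\theta \to 0$ sufficiently slowly. Then
\[\int_M \big( 1 - \zeta_j^2 + |d\zeta_j|_{g^{j-1}}^2 \big) \, d\mu^j \to 0.\]
By (iii), $g^j \leq (1+o(1)) \, g^{j-1}$ on the support of $\zeta_j$. Hence the normalization $\mu^{j-1}$ of $\zeta_j^2 \mu^j$ is an almost ground state for $g^{j-1}$.

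Starting from $\mu^N$, we arrive at a measure $\mu = \mu^q$ whose total variation distance from $\mu^N$ tends to zero. Since
\[|d(\zeta_{q+1} \cdots \zeta_j)|_{g^j} \leq \sum_{q < i \leq j} |d\zeta_i|_{g^{i-1}} \, \zeta_{i+1} \cdots \zeta_j,\]
the measure $\mu$ is an almost ground state for each of $g^q,\ldots,g^N$. On its support these metrics agree up to a factor $1+o(1)$, and $Y = \nabla u$ and $t \leq z + o(1)$ for each stretching.

Say that $u$ is an approximate solution with datum $F$ if $u$, $F$, and $\int |\nabla u|^2 d\mu$ are uniformly bounded, and
\[\int_M (\alpha \, \nabla u \cdot \nabla \phi + (u-F) \, \phi) \, d\mu \to 0\]
whenever $\phi$ and $\int |\nabla \phi|^2 d\mu$ are uniformly bounded. For each $j$ we can write $\mu = \psi^2 m_{g^j}$ with $\int |\nabla \psi|^2 dm_{g^j} \to 0$. Integration by parts therefore shows that $G_\alpha w$ is an approximate solution with datum $w$. This proves (a). In view of (\ref{caccioppoli}), the same argument applies to an exact solution of $u - \alpha \Delta u = F$ on $(M,g^j,m_{g^j})$, provided that $F$ is bounded.

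Let $z$ be the function in (ii) associated with $G_\alpha w$, rescaled in the same way. Testing the equations for $z$ and $G_\alpha \phi$ against each other gives
\[\int_M \phi z \, d\mu = \int_M G_\alpha \phi \, (|\nabla w| - \alpha K a z) \, d\mu + o(1).\]
If $\phi \geq 0$, then $G_\alpha \phi \geq 0$ by (i). On the support of $\mu$, we have $z \geq |\nabla G_\alpha w| - o(1)$ and $az \geq \bar\kappa(DG_\alpha w) - o(1)$. This proves (b).

Now let $u = G_1 w$, and let $z$ be associated with $G_\alpha u$. Solve $\bar{z} - \alpha \Delta \bar{z} = |\nabla u|^2$ on the same weighted manifold as $z$. The maximum principle and Jensen's inequality give $z^2 \leq \bar{z} + o(1)$. By the product rule, $u^2$ is an approximate solution with datum $u^2 - 2\alpha(|\nabla u|^2 + u(u-w))$. Hence $2\alpha \bar{z}$ and the right hand side of (c) are approximate solutions with the same datum. Testing against their difference shows that it tends to zero in $L^2(\mu)$. This proves (c). \\

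Until the end of Proposition \ref{cheap}, we fix an admissible measure $\omega$, and $m$ denotes its projection to $X$. A polynomial is called \emph{regular} if it involves only the variables $x_j$ with $j > q$.

\begin{proposition}
\label{dirichlet}
For a suitable choice of the maps $Dx_j$, there is a closed operator $\nabla$ from $L^2(m)$ to $L^2(m;\R^n)$ with the following properties. The cylinder functions form a core, on which $\nabla w = \sum_j \partial_j w \, \nabla x_j$. We have $|\nabla x_j| \leq C_j$, and $\nabla w = Dw$ if $w$ is regular. The Markov semigroup $P_\tau$ of the Dirichlet form $\int |\nabla w|^2 dm$ satisfies
\begin{equation}
\label{gradient}
|\nabla P_\tau w| \leq P_\tau |\nabla w| - K \int_0^\tau P_r \, \kappa(\nabla P_{\tau-r} w) \, dr
\end{equation}
for all $w$ in the domain of $\nabla$. Here, $\kappa(\xi) = |\xi|_0^2/|\xi|$ and $|\xi|_0^2 = \sum_{i \leq q} (\xi \cdot \nabla x_i)^2$.
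\end{proposition}

\textbf{Proof.}
Let $\mathscr{V} \subset L^2(\omega;\R^n)$ consist of all limits of sequences $Dw_i$, where the $w_i$ are cylinder functions tending to zero in $L^2(m)$. Let $\nabla w$ be the projection of $Dw$ to $\mathscr{V}^\perp$. This operator is closable, and we pass to its closure. The space $\mathscr{V}$ is invariant under multiplication by cylinder functions, so the projection commutes with multiplication by $L^\infty(m)$. This gives the chain rule, and hence the Markov property.

By (a), $DG_\alpha w$ is orthogonal to $\mathscr{V}$. Thus $Dx_j = \nabla x_j$ for $j > q$. Condition (a) now says that $G_\alpha = (1-\alpha\Delta)^{-1}$, where $\Delta$ is the generator of $P_\tau$. In particular, the functions $u = G_1 w$ with $w \in \mathscr{P}$ are dense in the domain of $\nabla$.

For such a function $u$, the right hand side of (c), divided by $2\alpha$, is a function on $X$ with integral $\int |\nabla u|^2 d\omega$. It dominates $|\nabla G_\alpha u|^2$, which tends to $|\nabla u|^2$ in $L^1(\omega)$ as $\alpha \to 0$. So it tends to $|\nabla u|^2$ as well, and $|\nabla u|^2$ is a function on $X$. By density and polarization, so are all the products $\nabla x_i \cdot \nabla x_j$. After an orthogonal transformation at each point of $\Omega$, the vectors $\nabla x_j$ depend only on $x$.

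The conditional expectation of $\nabla u \cdot Dx_i$ given $x$ equals $\nabla u \cdot \nabla x_i$. This gives $|\nabla x_i| \leq C_i$. By Jensen's inequality, it also allows us to replace $\bar\kappa$ by $\kappa$ in (b). Therefore
\[|\nabla G_\alpha w| \leq G_\alpha \big( |\nabla w| - \alpha K \kappa(\nabla G_\alpha w) \big)\]
for regular $w$. Since $\kappa$ is Lipschitz in $\xi$, this extends to the whole domain. Iteration gives
\[|\nabla G_\alpha^l w| \leq G_\alpha^l |\nabla w| - \alpha K \sum_{i=1}^l G_\alpha^{l-i+1} \kappa(\nabla G_\alpha^i w).\]
Letting $\alpha \to 0$ and $l\alpha \to \tau$, we obtain (\ref{gradient}). \\

We record some standard consequences (cf. \cite{BGL}, Sections 4.7 and 5.5). Differentiate $P_r(\Phi(P_{\tau-r} w))$ in $r$, for $\Phi(s) = s^2$ and for $\Phi(s) = s \log s$, and use (\ref{gradient}). This gives
\begin{align}
2\tau \, |\nabla P_\tau w|^2 &\leq P_\tau(w^2), \label{poincare} \\
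\tau \, |\nabla P_\tau w|^2 &\leq P_\tau w \, \big( P_\tau(w \log w) - P_\tau w \log P_\tau w \big) \label{log.sobolev}
\end{align}
for bounded $w$, with $w \geq 0$ in the second case. Let $\Lip$ be the space of bounded functions in the domain of $\nabla$ with bounded gradient. For $w \in \Lip$ there are regular polynomials $w_i$ such that
\begin{equation}
\label{approximation}
w_i \to w \quad \text{and} \quad \nabla w_i \to \nabla w \quad \text{boundedly almost everywhere.}
\end{equation}
Indeed, by (\ref{gradient}) we may approximate $w$ by $G_\alpha w$. By (\ref{poincare}), we may then approximate $G_\alpha w$ by $G_\alpha \phi$, where $\phi$ is a polynomial close to $w$ in measure. To keep the gradients bounded uniformly in $\alpha$, choose $\phi$ so close to $w$ that $\|\nabla G_\alpha(\phi - w)\|_{L^{1/\alpha}} \leq \alpha$. Accordingly, ``boundedly'' in (\ref{approximation}) means that the functions and their gradients are bounded in $L^l(m)$ for every finite $l$. In particular, the convergence holds in all these spaces.

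From now on, $p = 8/7$. The dimension enters through the next lemma and through (\ref{fisher}) below.

\begin{lemma}
\label{moments}
The operator $\nabla P_\tau$ extends continuously from $L^p$ to $L^1$. Let $\rho = \sum_a \rho_a$ be a finite sum of non-negative functions in $L^p$. Put $r_a = P_\tau \rho_a$ and $s_a = \sqrt{\tau} \, \nabla r_a/r_a$, with $s_a = 0$ where $r_a = 0$. Then, for each $l \geq 1$,
\[\sum_a r_a \, |s_a|^l \leq C(n,l) \, (P_\tau \rho^p)^{1/p}.\]
\end{lemma}

\textbf{Proof.}
By (\ref{log.sobolev}) and Jensen's inequality,
\[\tau \, |\nabla P_\tau w|^2 \leq 8 \, (P_\tau w)^2 \, \log \frac{(P_\tau w^p)^{1/p}}{P_\tau w} \leq C \, (P_\tau w^p)^{2/p}\]
for $w \geq 0$. This gives the extension. Apply the first inequality to all partial sums of the $\rho_a$. At a given point, choose the partial sum over those $a$ with $s_a \cdot e \geq R$, where $R > 0$ and $\pm e$ is a coordinate vector in $\R^n$. We find that the corresponding $r_a$ add up to at most $e^{-R^2/8} (P_\tau \rho^p)^{1/p}$. Integration in $R$ completes the proof. \\

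\noindent\textit{Step 3: The second variation.}
Let $\Theta$ be a probability measure on the continuous paths $c: [0,1] \to X$. We say that $\Theta$ has \emph{density} $\rho$ if the law of $c(s)$ under $d\Theta \, ds$ is $\rho m$. A \emph{velocity} for $\Theta$ is an integrable map $v = v(c,s) \in \R^n$ such that, for almost every $c$, each $x_j \circ c$ is absolutely continuous and
\begin{equation}
\label{velocity}
\frac{d}{ds} \, x_j(c(s)) = v \cdot \nabla x_j(c(s)).
\end{equation}
We always project $v$ to the span of the vectors $\nabla x_j$, which makes it unique. If $\rho \in L^p$ and $v \in L^2$, then by (\ref{approximation}) the identity (\ref{velocity}) holds weakly with any $w \in \Lip$ in place of $x_j$.

Let $\mathscr{L}$ be the space of continuous loops $\R/\mathbb{Z} \to X$ whose projection to $M$ is non-contractible. A \emph{plan} is a probability measure on $\mathscr{L}$ which is invariant under rotations of $\R/\mathbb{Z}$, and which has a density in $L^p$ and a velocity in $L^2$. Since $|v|_0$ is the speed of the projected loop in $(M,g_0)$, almost every loop of a plan satisfies
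\begin{equation}
\label{length}
\int_0^1 |v|_0 \, ds \geq \pi.
\end{equation}
The aim of this step is to show that no plan exists.

For a parameter $\nu > 0$, let $\ell(v) = \sqrt{\nu^2 + |v|^2} - \nu + \nu |v|^2$, and let $\ell^*$ be the Legendre transform of $\ell$. Both functions are radial and uniformly convex, vanish at $0$, and have bounded second and third derivatives. We write $\ell'$ and $\ell''$ for the gradient and the Hessian of $\ell$. The \emph{action} of $\Theta$ is $\mathscr{A}(\Theta) = \iint \ell(v) \, ds \, d\Theta$.

\begin{lemma}
\label{compactness}
A sequence of probability measures on paths with $\mathscr{A}$ and $\|\rho\|_p$ bounded has a weakly convergent subsequence. The limit has a density and a velocity, and both $\mathscr{A}$ and $\|\rho\|_p$ are lower semicontinuous.
\end{lemma}

\textbf{Proof.}
Each coordinate has bounded mean $H^1$ norm, so the sequence is tight. The densities converge weakly in $L^p$ along a subsequence. We pass to a limit of the joint laws of $(c,s,v)$, and test the weak form of (\ref{velocity}) against bounded continuous functions of $c$. Replacing $\nabla x_j$ by a continuous field $\xi$ causes an error of at most $C \|v\|_2 \|\rho\|_p^{1/2} \|\nabla x_j - \xi\|_{16}$. Hence the tested identity passes to the limit. The conditional expectation of $v$ given $(c,s)$ is then a velocity, and Jensen's inequality bounds its action. \\

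The following lemma estimates the effect of the heat flow on the action. Let $\sigma$ be the law of $(c(s),v)$ under a plan with density $\rho$. For $\tau > 0$ and $\theta \in \R$, let $B(\tau,\theta)$ be the supremum of
\[\sum_a \Big[ \int v \cdot \nabla P_\tau w_a \, d\sigma_a - \int \big( \theta\tau \, \nabla P_\tau \rho_a \cdot \nabla w_a + P_\tau \rho_a \; \ell^*(\nabla w_a) \big) \, dm \Big].\]
The supremum is taken over all finite decompositions $\sigma = \sum_a \sigma_a$ into non-negative measures and all $w_a \in \Lip$. Here, $\rho_a m$ is the projection of $\sigma_a$ to $X$.

\begin{lemma}
\label{heat}
Put $E(\tau,\theta) = \frac{1}{2} B(\tau,\theta) + \frac{1}{2} B(\tau,-\theta) - \int \ell(v) \, d\sigma$. Then $E(\tau,\theta) \leq C\theta^2 \tau$, where $C$ is independent of $\tau$ and $\theta$. Moreover, for fixed $\theta$,
\[\limsup_{\tau \to 0} \frac{E(\tau,\theta)}{\tau} \leq \int \Big( \frac{\theta^2}{4} \tr \ell''(v) - K \, |v| \, \kappa(\ell'(v)) \Big) \, d\sigma.\]
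\end{lemma}

\textbf{Proof.}
Consider competitors for $B(\tau,\theta)$ and $B(\tau,-\theta)$. The sums do not change if we split a measure $\sigma_a$ and give each piece the same function. We may therefore use one decomposition for both, with functions $w_a^+$ and $w_a^-$, and we may refine it further. All error terms below are uniform in the decomposition and in these functions. Let $w_a = \frac{1}{2}(w_a^+ + w_a^-)$, and define $r_a$ and $s_a$ as in Lemma \ref{moments}. Put
\[J_a^r(w) = \int v \cdot \nabla P_r w \, d\sigma_a - \int P_r \rho_a \; \ell^*(\nabla w) \, dm.\]
By (\ref{gradient}) and Young's inequality $|v||\xi| \leq \ell(v) + \ell^*(\xi)$, we have
\begin{equation}
\label{J}
J_a^\tau(w) \leq \int \ell(v) \, d\sigma_a - K \int_0^\tau \!\! \int |v| \, P_r \, \kappa(\nabla P_{\tau-r} w) \, d\sigma_a \, dr.
\end{equation}

Let $A(\xi)$ be the inverse of the Hessian of $\ell^*$ at $\xi$. It is bounded and Lipschitz, and $A(\ell'(v)) = \ell''(v)$. For all $\xi,\zeta,b \in \R^n$, the quantity
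\[b \cdot \zeta + \ell^*(\xi) - \tfrac{1}{2} \ell^*(\xi+\zeta) - \tfrac{1}{2} \ell^*(\xi-\zeta)\]
is negative unless $|\zeta| \leq C|b|$. It is therefore at most $C|b|^2$, and also at most $\frac{1}{2} A(\xi)(b,b) + C|b|^3$. We apply this with $\xi \pm \zeta = \nabla w_a^\pm$ and $b = -\theta\sqrt{\tau} \, s_a$. By Lemma \ref{moments}, the average of the two sums is at most $\sum_a J_a^\tau(w_a) + C\theta^2\tau$. Together with (\ref{J}), this gives the first assertion. For fixed $\theta$, the average is also at most
\begin{equation}
\label{average}
\sum_a J_a^\tau(w_a) + \frac{\theta^2\tau}{2} \sum_a \int r_a \, A(\nabla w_a)(s_a,s_a) \, dm + o(\tau).
\end{equation}
In proving the second assertion, we may assume that $\sum_a J_a^\tau(w_a) \geq \int \ell \, d\sigma - C\tau$ for a large constant $C$. Other competitors satisfy the claimed bound already.

Fix $\delta > 0$. Since $\ell'(v)$ lies in the span of the $\nabla x_j$, there are a finite Borel partition $\{O_i\}_{i \geq 0}$ of $X \times \R^n$ and linear polynomials $\phi_i$ such that
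\[\sum_i \int_{O_i} |\ell'(v) - \nabla \phi_i|^2 \, d\sigma \leq \delta^2.\]
Let $\bar\rho_i m$ be the projection of $\sigma|_{O_i}$. We can arrange that $\|\bar\rho_0\|_p \leq \delta$, and that $\bar\rho_i$ is bounded for $i \geq 1$. After refining, each $\sigma_a$ is concentrated on one $O_i$. We then write $a \in i$ and $\phi_a = \phi_i$.

Let $0 \leq r \leq \tau$. The sum $\sum_a J_a^r(\phi_a)$ does not depend on the refinement, and it is at least $\int \ell \, d\sigma - C\delta^2 - o(1)$ as $\tau \to 0$. By (\ref{gradient}) and Jensen's inequality, $J_a^r(P_{\tau-r} w_a) \geq J_a^\tau(w_a)$. On the other hand, $J_a^r \leq \int \ell \, d\sigma_a$ at the midpoint of $\phi_a$ and $P_{\tau-r} w_a$. The uniform convexity of $\ell^*$ therefore gives
\[\sum_a \int P_r \rho_a \; |\nabla P_{\tau-r} w_a - \nabla \phi_a|^2 \, dm \leq C\delta^2 + o(1).\]
By the Cauchy--Schwarz inequality, we may now replace $\nabla P_{\tau-r} w_a$ by $\nabla \phi_a$ in (\ref{J}). This yields
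\begin{equation}
\label{curvature.term}
\sum_a J_a^\tau(w_a) \leq \int \ell \, d\sigma - K\tau \int |v| \, \kappa(\ell'(v)) \, d\sigma + (C\delta + o(1)) \, \tau.
\end{equation}
In the same way, Lemma \ref{moments} allows us to replace $A(\nabla w_a)$ by $A(\nabla \phi_a)$ in (\ref{average}), and to discard the terms with $a \in 0$. The error is again $(C\delta + o(1))\tau$.

It remains to treat $a \in i$ for a fixed $i \geq 1$. Put $\tilde{r}_a = P_\tau(\bar\rho_i \rho_a)$. For constants $c_a$, we have $(\sum_{a \in i} c_a \rho_a)^2 \leq \bar\rho_i \sum_{a \in i} c_a^2 \rho_a$. By (\ref{poincare}), at almost every point the inequality
\[2 \, \Big| \sum_{a \in i} c_a r_a s_a \Big|^2 \leq \sum_{a \in i} c_a^2 \, \tilde{r}_a\]
holds for all choices of the $c_a$. Given $\delta' > 0$, call $a$ good at a point if $\tilde{r}_a \leq (\bar\rho_i + \delta') r_a$ there. For a unit vector $e$, take $c_a = s_a \cdot e$ if $a$ is good, and $c_a = 0$ otherwise. We obtain
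\begin{equation}
\label{fisher}
\sum_{a \in i, \; a \text{ good}} r_a \, s_a \otimes s_a \leq \tfrac{1}{2} \, (\bar\rho_i + \delta') \, \mathrm{id}_{\R^n}.
\end{equation}
Moreover,
\[\sum_{a \in i} |\tilde{r}_a - \bar\rho_i r_a| \leq \|\bar\rho_i\|_\infty \, \big( P_\tau \bar\rho_i^2 - 2\bar\rho_i P_\tau \bar\rho_i + \bar\rho_i^2 \big)^{1/2},\]
and the right hand side tends to zero in $L^1$. Hence the $r_a$ which are not good have total integral $o(1)$. By Lemma \ref{moments} with $l=4$, their contribution is $o(1)$. Since $\delta'$ is arbitrary, we conclude that
\begin{align*}
\sum_{i \geq 1} \sum_{a \in i} \int r_a \, A(\nabla \phi_i)(s_a,s_a) \, dm
&\leq \frac{1}{2} \sum_{i \geq 1} \int \bar\rho_i \tr A(\nabla \phi_i) \, dm + o(1) \\
&\leq \frac{1}{2} \int \tr \ell''(v) \, d\sigma + C\delta + o(1).
\end{align*}
We insert this and (\ref{curvature.term}) into (\ref{average}), and let $\tau \to 0$ and then $\delta \to 0$. \\

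\begin{proposition}
\label{second.variation}
Let $\delta > 0$, and suppose that $\Theta$ minimizes $\mathscr{A}(\Theta) + \delta \|\rho\|_p$ among all plans. Then
\[K \int |v| \, \kappa(\ell'(v)) \, d\sigma \leq \pi^2 \int \tr \ell''(v) \, d\sigma.\]
\end{proposition}

\textbf{Proof.}
Let $\tau(s) = \varepsilon \sin^2(\pi s)$ and $\theta(s) = 2\pi \cot(\pi s)$, so that $\dot\tau = \theta\tau$. Put $B_\varepsilon = \int_0^1 B(\tau(s),\theta(s)) \, ds$. The substitution $s \mapsto 1-s$ preserves $\tau$ and reverses $\theta$. Since $\theta^2 \tau \leq 4\pi^2 \varepsilon$, Lemma \ref{heat} and Fatou's lemma give
\[B_\varepsilon \leq \mathscr{A}(\Theta) + \frac{\varepsilon}{2} \int \big( \pi^2 \tr \ell''(v) - K |v| \, \kappa(\ell'(v)) \big) \, d\sigma + o(\varepsilon).\]
It is therefore enough to find a plan with action at most $B_\varepsilon + o(\varepsilon)$ whose density has norm at most $\|\rho\|_p + o(\varepsilon)$.

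Take a finite Borel partition $\{\mathscr{L}_a\}$ of $\mathscr{L}$ in which one set has very small measure and all other sets have very small diameter. Let $\sigma_a^s$ be the law of $(c(s),v(c,s))$ under $\Theta|_{\mathscr{L}_a}$, and let $\rho_a^s m$ be its projection. By rotation invariance, $\sum_a \sigma_a^s = \sigma$ for almost all $s$. Put $r_a^s = P_{\tau(s)} \rho_a^s$. For each cylinder function $w$, the integral $\int w \, r_a^s \, dm$ is absolutely continuous in $s$, with derivative
\[\int v \cdot \nabla P_\tau w \, d\sigma_a^s - \theta\tau \int \nabla r_a^s \cdot \nabla w \, dm.\]
By the definition of $B$, this is a bounded linear functional of $\nabla w \in L^2(r_a^s m)$. We integrate it in $s$, subtract $\iint \ell^*(\nabla w) \, r_a^s \, dm \, ds$, and maximize over the closure of the time-dependent gradients. If $\xi_a$ is the maximizer, then $v_a = (\ell^*)'(\xi_a)$ satisfies
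\[\frac{d}{ds} \int w \, r_a^s \, dm = \int v_a \cdot \nabla w \; r_a^s \, dm, \qquad \sum_a \iint \ell(v_a) \, r_a^s \, dm \, ds \leq B_\varepsilon.\]

We now use the superposition principle in $\R^{\mathbb{N}}$ (\cite{Ambrosio-Trevisan}, Theorem 7.1). It concerns a weakly continuous curve of probability measures which solves the continuity equation, tested against cylinder functions, for a Borel vector field with integrable components. It asserts that these measures are the marginals of a measure on integral curves of the field. We obtain measures $\tilde\Theta_a$ on paths in $X$ with marginals $r_a^s m$. Their sum $\tilde\Theta$ has marginals $(P_{\tau(s)} \rho) m$ and action at most $B_\varepsilon$. Almost every path of $\tilde\Theta_a$ begins and ends in the closure of $\{c(0): c \in \mathscr{L}_a\}$.

We must also control the homotopy class. Fix $d > 0$ so that any two loops in $M \subset \R^q$ at uniform distance at most $4d$ are homotopic. In each set $\mathscr{L}_a$ of small diameter and positive measure, choose a loop $c_a$ for which $\int |v|^2 ds$ is at most its average over $\mathscr{L}_a$. Let $d_a^s(x)$ be the Euclidean distance between the projections of $x$ and $c_a(s)$ to $M$. Then $\rho_a^s$ is concentrated on $\{d_a^s \leq d\}$.

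Divide $M$ into finitely many Borel sets of diameter at most $d/4$, and let $X_i$ be their preimages in $X$. If the projections of $X_i$ and $X_j$ are at least $d/2$ apart, then $\int_{X_i} P_\tau 1_{X_j} \, dm \leq e^{-1/(C\tau)}$. This is the Davies--Gaffney estimate \cite{Davies}. It follows by differentiating $\int e^{2\phi} (P_\tau 1_{X_j})^2 dm$ in $\tau$, where $\phi$ is a multiple of a distance function on $\R^q$. Summing over such pairs and using H\"older's inequality, we get
\[\sum_a \int_{\{d_a^s \geq 2d\}} r_a^s \, dm \leq \sum_{(i,j)} \int_{X_i} \rho \, P_{\tau(s)} 1_{X_j} \, dm \leq C e^{-1/(C\varepsilon)}.\]
If $d_a^s$ reaches the value $3d$ along a path of $\tilde\Theta_a$, then the speeds of that path and of $c_a$ have total integral at least $d$ over the times when $d_a^s \geq 2d$. By the Cauchy--Schwarz inequality, these paths have total measure at most $C e^{-1/(C\varepsilon)}$. The constant does not depend on the partition.

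For fixed $\varepsilon$, we make the partition finer and finer and apply Lemma \ref{compactness}. The limit is concentrated on closed paths, and it gives $\mathscr{L}$ measure at least $1 - Ce^{-1/(C\varepsilon)}$. Its action is at most $B_\varepsilon$, and its density $\int_0^1 P_{\tau(s)} \rho \, ds$ has norm at most $\|\rho\|_p$. Restricting to $\mathscr{L}$, normalizing, and averaging over rotations gives the required plan. \\

\begin{proposition}
\label{no.plan}
There is no plan.
\end{proposition}

\textbf{Proof.}
Suppose that plans exist. Let $L$ be the infimum, over all plans, of the essential infimum of $\int_0^1 |v| \, ds$. By (\ref{length}), $L > 0$. We regard $\ell$ also as a function of $|v|$.

We claim that the infimum of $\mathscr{A}$ is at most $\ell(L)$. Given $L' > L$, we can restrict a suitable plan so that all its loops satisfy $\int |v| \, ds \leq L'$. Reparametrize each loop proportionally to $\int (\min\{|v|,R\} + 1/R) \, ds$, and average over rotations. The density grows by a factor of at most $R^2+1$. Where $|v| \leq R$, the new speed is at most $L' + 1/R$. The remaining part contributes at most $\frac{C}{R} \|v\|_2^2$ to the action. Letting $R \to \infty$ and $L' \to L$ proves the claim.

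By Lemma \ref{compactness}, there is a minimizer of $\mathscr{A} + \delta \|\rho\|_p$ for each $\delta > 0$. Its action is at most $\ell(L) + o(1)$ as $\delta \to 0$. Since $\int |v| \, d\sigma \geq L$ and $\ell$ is increasing and uniformly convex, it follows that $\int (|v|-L)^2 d\sigma \to 0$. Now
\[|v| \, \kappa(\ell'(v)) = \frac{\dot\ell(|v|)}{|v|} \, |v|_0^2, \qquad \tr \ell''(v) = \ddot\ell(|v|) + (n-1) \, \frac{\dot\ell(|v|)}{|v|},\]
and $\int |v|_0^2 \, d\sigma \geq \pi^2$ by (\ref{length}). Letting $\delta \to 0$ in Proposition \ref{second.variation}, we obtain
\[K \leq n-1 + L \, \ddot\ell(L)/\dot\ell(L).\]
The number $L$ does not depend on $\nu$, and the last term tends to zero as $\nu \to 0$. This contradicts $K > n-1$. \\

\noindent\textit{Step 4: Increasing the systole.}
A \emph{seminorm} is a continuous function $F(x,\dot{x})$ on $X \times \R^{\mathbb{N}}$ which depends on finitely many coordinates and is a seminorm in $\dot{x}$. It defines a length $L_F(c)$ for each loop $c$ with Lipschitz coordinates. It also defines a function on $\Omega$,
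\[|F| = \max_{|v| \leq 1} F \big( x,(v \cdot Dx_j)_{j \geq 1} \big).\]
We write $\|F\|$ for the norm of $|F|$ in $L^8(\omega)$.

\begin{proposition}
\label{duality}
For each $\delta > 0$, there is a seminorm $F$ with $\|F\| \leq \delta$ such that $L_F(c) \geq 10$ for all $c \in \mathscr{L}$ with Lipschitz coordinates.
\end{proposition}

\textbf{Proof.}
Otherwise there is a constant $C$ such that $\inf L_F \leq C\|F\|$ for all $F$. We will construct a plan. Given finitely many seminorms $F_i$, we apply this inequality to their convex combinations. By the separation theorem in finite dimensions, there is a finitely supported probability measure on $\mathscr{L}$ for which each $L_{F_i}$ has mean at most $C\|F_i\|$, up to an arbitrarily small error.

Let $F_0 = \sum_j 2^{-j} C_j^{-1} |\dot{x}_j|$, so that $|F_0| \leq 1$. We include a long partial sum of $F_0$ among the $F_i$, and set the remaining coordinates of the loops equal to zero. Then $L_{F_0}$ has mean at most $C+1$. If the loops are parametrized with constant $F_0$-speed, these measures are tight. We let the $F_i$ exhaust a countable dense family and pass to a limit $\Theta$. Since $L_F + \varepsilon L_{F_0}$ is lower semicontinuous for each $\varepsilon > 0$, we obtain
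\begin{equation}
\label{modulus}
\int L_F \, d\Theta \leq C \, \|F\|
\end{equation}
for all $F$. We again parametrize the loops with constant $F_0$-speed, which is bounded below on $\mathscr{L}$. Let $\varphi \geq 0$ be a cylinder function. Applying (\ref{modulus}) to the partial sums of $\varphi F_0$ shows that $\Theta$ has a density in $L^p$.

Next, let $\phi_1,\phi_2,\ldots$ be the rational linear combinations of the $x_j$ with $j > q$. We apply (\ref{modulus}) to
\[F = \varphi \, \max_{i \leq N} \frac{|\phi_i(\dot{x})|}{|\nabla \phi_i| + \varepsilon}.\]
This is allowed, because the coefficients are limits almost everywhere of uniformly bounded cylinder functions. Since $D\phi_i = \nabla \phi_i$, we have $|F| \leq \varphi$. Let $N \to \infty$ and $\varepsilon \to 0$. It follows that there is a measurable map $v$ which satisfies (\ref{velocity}) for $j > q$, and
\[\iint \varphi(c(s)) \, |v| \, ds \, d\Theta \leq C \, \|\varphi\|_8.\]
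By this bound and (\ref{approximation}), the identity (\ref{velocity}) holds for $j \leq q$ as well. We restrict $\Theta$ to a set of positive measure on which $\int |v| \, ds$ is bounded. Then we reparametrize proportionally to $\int (1+|v|) \, ds$, normalize, and average over rotations. The result has bounded velocity and a density in $L^p$. This contradicts Proposition \ref{no.plan}. \\

A \emph{detector} is a finite family of cylinder functions $w_a: X \to [0,1]$ and weights $t_a > 0$ with the following property. For each $c \in \mathscr{L}$, the functions $w_a$ which oscillate by at least $\frac{1}{2}$ along $c$ have total weight at least $1$. The \emph{cost} of a detector is the continuous function
\[V = \sum_a t_a \, (|Dw_a|^2 + |Dw_a|^8)\]
on $\Omega$. These notions do not depend on $\omega$, and the costs form a convex set. As an example, fix smooth functions $\vartheta_l: M \to [0,1]$, supported in contractible balls, such that the sets $\{\vartheta_l = 1\}$ cover $M$. With weights $1$, they form a detector.

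\begin{proposition}
\label{cheap}
There are detectors for which $\int V \, d\omega$ is arbitrarily small.
\end{proposition}

\textbf{Proof.}
Let $T$ be large, and let $\delta$ be small depending on $T$. Take $F$ as in Proposition \ref{duality}. After adding a small multiple of the Euclidean norm, we may assume that $\|F\| \leq 2\delta$ and that $F$ is a continuous Finsler metric on a finite product $M \times \prod_{q<j \leq N} [-C_j,C_j]$. Its balls of radius $3$ contain no non-contractible loops.

By smoothing the distance functions from the points of a fine net, we obtain a finite Borel partition $\{E_a\}$ of $X$ and cylinder functions $d_a$ with three properties: $|Dd_a| \leq 2|F|$, $d_a \leq \frac{1}{2}$ on $E_a$, and no loop in $\mathscr{L}$ is contained in $\{d_a < 2\}$.

Let $r_a = P_T 1_{E_a}$, so that $\sum_a r_a = 1$. The function $\chi(2d_a - 1)$ vanishes on $E_a$ and equals $1$ where $d_a > 1$. By Lemma \ref{moments},
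\begin{equation}
\label{leak}
\sum_a \int_{\{d_a > 1\}} r_a \, dm \leq C \int_0^T \!\! \int |F| \sum_a |\nabla P_\tau 1_{E_a}| \, d\omega \, d\tau \leq C \sqrt{T} \, \delta.
\end{equation}
For a large integer $I$ and $1 \leq i \leq I$, define
\begin{gather*}
w_{a,i} = \chi(2-d_a) \, \chi(2^i r_a - 1), \\
\Sigma = \sum_{a,i} 2^{-i} \chi(2w_{a,i} - 1), \qquad \varphi = \chi(2 - 16\Sigma).
\end{gather*}
Consider the functions $w_{a,i}$ with weights $16 \cdot 2^{-i}$, together with the functions $\varphi \vartheta_l$ with weights $1$.

If the $r_a$ are replaced by arbitrary polynomials, this family is a detector. To see this, let $c \in \mathscr{L}$. If $\Sigma \leq \frac{1}{16}$ along $c$, then $\varphi = 1$ along $c$, and the functions $\varphi \vartheta_l$ suffice. Otherwise, there is a point of $c$ at which the functions with $w_{a,i} \geq \frac{1}{2}$ have total weight at least $1$. Each of them vanishes somewhere on $c$. By (\ref{approximation}), it is therefore enough to estimate the cost for the functions $r_a$ themselves, with $Dr_a$ read as $\nabla r_a$.

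The gradient $Dw_{a,i}$ vanishes unless $2^{-i} \leq r_a$, and its size is at most $C(|F| + |\nabla r_a|/r_a)$. Lemma \ref{moments} gives
\[\sum_{a,i} 2^{-i} |Dw_{a,i}|^l \leq C \, (|F|^l + T^{-l/2}) \qquad \text{for } l = 1,2,8.\]
In particular, $|D\varphi| \leq C(|F| + T^{-1/2})$.

If $d_a \leq 1$ and $r_a \geq 2^{1-I}$, then $w_{a,i} = 1$ for some $i$ with $2^{-i} \geq r_a/4$. For large $I$, this implies
\[\Sigma \geq \frac{1}{4} \sum_{a: \, d_a \leq 1} r_a - \frac{1}{16}.\]
Thus $\sum_{a: \, d_a > 1} r_a \geq \frac{1}{4}$ wherever $\varphi \neq 0$. By (\ref{leak}), this set has measure at most $C\sqrt{T} \delta$. Altogether,
\[\int V \, d\omega \leq C \, (T^{-1} + \delta^2 + \sqrt{T} \, \delta),\]
where $C$ is independent of $T$ and $\delta$. \\

On the other hand, maximality forces every detector to have a definite cost.

\begin{proposition}
\label{expensive}
There is a constant $\eta_0 > 0$ such that, for every detector, some admissible measure $\omega$ satisfies $\int V \, d\omega \geq \eta_0$.
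\end{proposition}

\textbf{Proof.}
Let $N$ be so large that the detector depends only on $x_1,\ldots,x_N$. Put $g = g_k^N$, and regard $w_a$ and $V$ as functions on $M$ by means of $\iota_k^N$. The function $\Phi(y) = y/(1-y^2)^2$ on $(-1,1)$ satisfies $1 \leq \dot\Phi \leq C(1 + |\Phi|^{3/2})$. Hence there is an absolute constant $C_0$ such that
\[\Phi^2 - 4\dot\Phi \, r^2 \geq -C_0 \, (r^2 + r^8) \qquad \text{for all } r \geq 0.\]
For $\varepsilon > 0$, let $\Lambda_\varepsilon$ be the minimum of $Q_g(\mu) - C_0 \varepsilon \int V d\mu$, and let $m$ now denote the minimizer. Then
\[S(g,m) - K \tr_g g_0 = \Lambda_\varepsilon + C_0 \varepsilon V.\]

We keep $m$ fixed and enlarge the metric once for each index $a$. Put $s = \sqrt{\varepsilon t_a}$. By Lemma \ref{existence}, we can solve
\[\dv \frac{\nabla u_a}{\sqrt{1+|\nabla u_a|^2}} = s \, \Phi \Big( \frac{8(u_a - s w_a)}{s} \Big)\]
in the current metric. We then add $du_a^2$ to that metric. Write $b = |\nabla u_a|/\sqrt{1+|\nabla u_a|^2}$. By (\ref{graph}), the function $S$ changes by at least
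\begin{align*}
s^2 \Phi^2 + 16 \dot\Phi \, (b^2 - sb|\nabla w_a|) &\geq s^2 (\Phi^2 - 4\dot\Phi \, |\nabla w_a|^2) \\
&\geq -C_0 \varepsilon t_a \, (|dw_a|_g^2 + |dw_a|_g^8).
\end{align*}
The final metric $\hat{g} = g + \sum_a du_a^2$ therefore satisfies $\Lambda(\hat{g}) \geq \Lambda_\varepsilon$.

We have $|u_a - sw_a| < s/8$. So if $w_a$ oscillates by at least $\frac{1}{2}$ along a loop, then $u_a$ oscillates by at least $s/4$. For a non-contractible loop $\gamma$, Minkowski's inequality gives
\[L_{\hat{g}}(\gamma)^2 \geq L_g(\gamma)^2 + \sum_a \Big( \int_\gamma |du_a| \Big)^2 \geq \sys(M,g)^2 + \frac{\varepsilon}{16}.\]
Since $V$ is bounded independently of $k$, the metric $\hat{g}$ lies in $\mathscr{G}$ if $\varepsilon$ is small and $k$ is large. The sequence $g_k^N$ is maximizing, so $\Lambda_\varepsilon + \eta\varepsilon/16 \leq \Lambda(g) + \delta_k$, where $\delta_k \to 0$ does not depend on $\varepsilon$. In other words,
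\[Q_g(m) - \Lambda(g) + \frac{\eta\varepsilon}{16} \leq C_0 \varepsilon \int_M V \, dm + \delta_k.\]
Choose $\varepsilon = \varepsilon_k \to 0$ so that $\delta_k/\varepsilon_k \to 0$. The measures $m$ then form an almost ground state for $g_k^N$, and $\liminf \int V dm \geq \eta/(16 C_0)$. Proposition \ref{admissible} gives the assertion with $\eta_0 = \eta/(16C_0)$. \\

We can now finish the proof of Theorem \ref{gap}. The admissible measures form a compact convex set, which is non-empty by Proposition \ref{expensive}. The costs form a convex set of continuous functions. By the minimax theorem,
\[\inf_V \, \max_\omega \int V \, d\omega = \max_\omega \, \inf_V \int V \, d\omega.\]
The left hand side is at least $\eta_0$ by Proposition \ref{expensive}. The right hand side vanishes by Proposition \ref{cheap}. This contradiction proves the theorem.

\end{document}
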